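\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ob}{\bar\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}

\title{Self-Similar Walls and the Lagrange Form of the\\ $b$-adic Littlewood Conjecture}
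\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $b\ge2$ be an integer. The Lagrange form of the $b$-adic Littlewood Conjecture asserts that, for every real $\alpha$, the Lagrange constants of $\alpha,b\alpha,b^2\alpha,\dots$ have infimum zero. This paper disproves it whenever $b^4+b^2+1$ is a sum of two squares. Such bases include $48$ and a multiple of any given integer.

\medskip\noindent The same construction gives bounded, non-compact orbits of the diagonal group on the Hilbert modular spaces of infinitely many real quadratic fields, including $\Q(\sqrt3)$ and $\Q(\sqrt5)$. Both results follow from one inequality over a general number field.

\medskip\noindent The method carries the self-similar tilings found in number walls over finite fields to characteristic zero. The two-point Pad\'e table attached to the product $\prod_k(1\pm\sqrt3\,t^{2^k}+t^{2^{k+1}})$ is shown to consist of finitely many tiles and to have bounded denominators. The variable $t$ can therefore be replaced by a number at no loss.
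\end{abstract}

\tableofcontents

\section{Introduction}

Write $|\langle x\rangle|$ for the distance from a real number $x$ to $\Z$. Given an integer $b\ge2$, put $|n|_b=b^{-k}$, where $b^k$ is the largest power of $b$ dividing $n$. De Mathan and Teuli\'e \cite{dMT} proposed the following relative of Littlewood's problem, here called the $b$-adic Littlewood Conjecture ($b$-LC): every real $\alpha$ satisfies
\[\inf_{n\ge1}n\cdot|n|_b\cdot|\langle n\alpha\rangle|=0 .\]
It is open for every $b$. For prime $b$, Einsiedler and Kleinbock \cite{EK} showed that the exceptions have Hausdorff dimension zero.

The \textbf{Lagrange constant} of $\alpha$ is $c(\alpha)=\liminf_{n\to\infty}n\,|\langle n\alpha\rangle|$. The next statement implies $b$-LC. Questions of this kind are discussed in \cite{BBEK}.

\begin{conjecture}[Lagrange form of $b$-LC]\label{conjL}
Every real $\alpha$ satisfies $\inf_{k\ge0}c(b^k\alpha)=0$.
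\end{conjecture}

\noindent This holds for quadratic irrationals by a theorem of Aka and Shapira \cite{AS}. It holds for all $\alpha$ if the powers of $b$ are replaced by all positive integers \cite{EFS}. It is the $b$-adic counterpart of a rigidity statement that goes back to Cassels and Swinnerton-Dyer \cite{CSD} and was formulated in general by Margulis \cite{Mar}.

\begin{conjecture}[Margulis]\label{conjM}
Let $n\ge3$. If a product of $n$ independent real linear forms in $n$ variables is bounded away from zero on $\Z^n\setminus\{0\}$, then it is proportional to a form with integer coefficients. Equivalently, bounded orbits of the diagonal group on $\SL_n(\R)/\SL_n(\Z)$ are compact.
\end{conjecture}

\noindent Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the bounded orbits have transversal dimension zero. Wang and Wei \cite{WW} recently found bounded non-compact orbits for symplectic groups and for proper subgroups of the diagonal group. They list Conjecture \ref{conjM} as open. For $n=4$ it contains the corresponding statement for $\SL_2(\R)^2/\SL_2(\OO_F)$, for each real quadratic field $F$.

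Much more is known over function fields. Adiceam, Nesharim and Lunnon \cite{ANL} disproved the $t$-adic Littlewood Conjecture in characteristic $3$, by recognising a number wall (an array of Toeplitz determinants) as a substitution tiling. Robertson \cite{Rob} developed the dictionary between number walls and approximation, and showed that such counterexamples transfer to all irreducible polynomials. Following \cite{GR}, Lai and Sprang \cite{LS} settled all odd characteristics by means of a functional equation under $t\mapsto t^2$. Huang and Shi \cite{HS} gave bounded non-closed diagonal orbits in positive characteristic.

These examples do not yield real numbers. A wall with bounded windows over a finite field automatically has finitely many local patterns. Over $\Q$, the coefficients of the Pad\'e approximants usually grow, and the information is lost once $t$ is given a numerical value. This paper exhibits a wall in characteristic zero for which this does not happen.

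\subsection{Statement of Results}

The first result is a transference principle. Let $\Z_b=\prod_{p\mid b}\Z_p$, and call a linear form over $\Z_b$ \textbf{primitive} if its coefficients generate the unit ideal. Throughout, $\|\cdot\|$ is the maximum norm.

\begin{theorem}[Transference]\label{transfer}
Let $b\ge2$, let $\beta\in\R$ be neither rational nor quadratic, and let $\lambda$ be a primitive linear form in two variables over $\Z_b$. Suppose there is $c>0$ such that, for all $k\ge0$ and all nonzero $\x=(X,Y)\in\Z^2$,
\begin{equation}\label{hyp}
\lambda(\x)\equiv0\pmod{b^k}\quad\Longrightarrow\quad\|\x\|\cdot|X-\beta Y|\ge c\,b^k .
\end{equation}
Then Conjecture \ref{conjL} is false for the base $b$.
\end{theorem}

\noindent The two main results are as follows.

\begin{theorem}\label{bases}
Let $b\ge2$ be such that $b^4+b^2+1$ is a sum of two squares. Then there is a real number $\alpha$ with
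\[\inf_{k\ge0}c(b^k\alpha)>0 .\]
The hypothesis holds for $b=48$, and for some multiple of any given positive integer.
\end{theorem}

\noindent In other words, a single constant bounds all but finitely many partial quotients of each $b^k\alpha$.

\begin{theorem}\label{fields}
Let $F$ be a real quadratic field with a unit $T\ne\pm1$ such that $T^4+T^2+1$ is a sum of two squares in $F$. Write $\x^{(1)},\x^{(2)}$ for the two real embeddings of $\x\in F^2$. There are two pairs $\lambda_1^\pm$ and $\lambda_2^\pm$ of independent real linear forms, with $\lambda_1^+$ of transcendental slope, such that
\[\inf_{\x\in\OO_F^2\setminus\{0\}}\ \prod_{j=1,2}\bigl|\lambda_j^+(\x^{(j)})\,\lambda_j^-(\x^{(j)})\bigr|>0 .\]
Hence the diagonal group has a bounded non-compact orbit on $\SL_2(\R)^2/\SL_2(\OO_F)$. The hypothesis holds for $\Q(\sqrt3)$, for $\Q(\sqrt5)$ and for infinitely many other fields.
\end{theorem}

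\noindent The linear factors of an integral form are proportional to forms with algebraic coefficients. Each of these fields therefore gives a counterexample to Conjecture \ref{conjM} with $n=4$.

Both theorems are special cases of one inequality. For a place $v$ of a number field, $|\cdot|_v$ extends a standard absolute value of $\Q$ and $d_v$ is the local degree.

\begin{theorem}\label{main}
Let $F$ be a number field and let $T\in F^\times$ be such that $T^4+T^2+1$ is a sum of two squares in $F$. Assume that $S=\{v:|T|_v\ne1\}$ contains all archimedean places. Then there are $c>0$ and, for each $v\in S$, independent linear forms $\lambda_v^\pm$ on $F_v^2$ such that
\begin{equation}\label{mainineq}
\prod_{v\in S}\Bigl(|T|_v^{k_v}\,|\lambda_v^+(\x)|_v^2+|T|_v^{-k_v}\,|\lambda_v^-(\x)|_v^2\Bigr)^{d_v}\ge c
\end{equation}
for all nonzero $S$-integral $\x\in F^2$ and all $m,n\in\Z$. Here $k_v=n$ if $|T|_v>1$ and $k_v=-m$ if $|T|_v<1$. For archimedean $v$, the slope of $\lambda_v^+$ is transcendental.
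\end{theorem}

The limits of these results should be stated plainly. They do not disprove $b$-LC itself, which would require the form $\lambda$ in \eqref{hyp} to be rational. They say nothing about Conjecture \ref{conjM} for $n=3$. Every base in Theorem \ref{bases} is divisible by $6$, so no prime base is obtained.

Three ideas are borrowed. The description of a wall by a finite set of tiles closed under a substitution is from \cite{ANL}. The use of $t\mapsto t^2$ to generate the wall is from \cite{LS}. Obtaining bounded partial quotients by specialising polynomial identities goes back at least to Shallit \cite{Sh}. The work here lies in the choice of tiles, the control of denominators, and the descent from $F(\sqrt3)$ to $F$.

\subsection{Structure of the Paper}

Section \ref{sec:transfer} proves Theorem \ref{transfer} and uses no walls. Section \ref{sec:walls} defines corners, tiles and walls. Section \ref{sec:lemmata} states three lemmata about them. Theorem \ref{main} is deduced in Section \ref{sec:spec}, and Theorems \ref{bases} and \ref{fields} in Section \ref{sec:apps}. The lemmata are proved in Section \ref{sec:comb}, where every computation can be done by hand. A glossary follows the bibliography.

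\section{From a $b$-adic Direction to Lagrange Constants}\label{sec:transfer}

The proof of Theorem \ref{transfer} rearranges blocks of the continued fraction of $\beta$. It uses strong approximation in the following form \cite{Nori,Weis}: \emph{a Zariski dense subgroup of $\SL_2(\Z)$ has open closure in $\SL_2(\Z_b)$.}

Primitive forms are considered up to units. They make up a compact space on which $\GL_2(\Z_b)$ acts on the right, and $\SL_2(\Z_b)$ acts transitively. For a word $U=a_1\cdots a_j$ in positive integers, put
\[M(U)=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_j\end{pmatrix}=\begin{pmatrix}p_{j-1}&p_j\\q_{j-1}&q_j\end{pmatrix}.\]

\begin{proof}[Proof of Theorem \ref{transfer}]
After an integral change of variables, $\beta=[0;a_1,a_2,\dots]$. The case $k=0$ of \eqref{hyp} shows that the $a_j$ are bounded, say by $A$. For $j\ge1$ let $\lambda_j=\lambda M(a_1\cdots a_j)$. If $\x=M(a_1\cdots a_j)\y$, then $\|\x\|\le2q_j\|\y\|$ and $|X-\beta Y|\le2\|\y\|/q_j$. Hence, for nonzero $\y\in\Z^2$,
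\begin{equation}\label{short}
\lambda_j(\y)\equiv0\pmod{b^k}\quad\Longrightarrow\quad4\|\y\|^2\ge c\,b^k .
\end{equation}

\emph{Return words.} Let $\lambda_*$ be the limit of a subsequence of $(\lambda_j)$. For $k\ge1$, the set $J_k=\{j:\lambda_j\equiv\lambda_*\bmod b^k\}$ is infinite. Let $\mathcal U_k$ be the semigroup generated by the words $a_{i+1}\cdots a_j$ with $i<j$ in $J_k$. The closure $H_k$ of $M(\mathcal U_k)$ in $\GL_2(\Z_b)$ is a closed subsemigroup of a compact group, so it is a group. It fixes $\lambda_*$ modulo $b^k$.

Since $(a_j)$ is not eventually periodic, there are $U,U'\in\mathcal U_k$ with $[0;UU\cdots]\ne[0;U'U'\cdots]$. These two numbers and their conjugates, which are negative, are the fixed points of $M(U)$ and $M(U')$. The four points are distinct, so $M(U)^2$ and $M(U')^2$ generate a Zariski dense subgroup of $\SL_2(\Z)$. Therefore $\lambda_*H_k$ is a neighbourhood of $\lambda_*$.

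\emph{Construction of $\alpha$.} Let $\eta$ be the form $(X,Y)\mapsto Y$. The closure of the set of all $M(U)$ is a group containing $\SL_2(\Z_b)$. So there is a word $U_0$ with $\eta M(U_0)\in\lambda_*H_1$. Suppose that $\eta M(U_0\cdots U_{k-1})\in\lambda_*H_k$. Some element of $H_k$ takes this form to $\lambda_*$. By density, some $U_k\in\mathcal U_k$ satisfies $\eta M(U_0\cdots U_k)\in\lambda_*H_{k+1}$. Set
\[\alpha=[0;U_0U_1U_2\cdots].\]
Let $M_j$ be the matrix of the first $j$ partial quotients of $\alpha$. From now on $q_j$ refers to $\alpha$. Fix $k$. Once $j$ is large, $\eta M_j$ is congruent modulo $b^k$ to one of the forms $\lambda_i$. Thus \eqref{short} holds for $\eta M_j$.

\emph{The Lagrange constants.} Let $n$ be large and suppose that $\delta=n|\langle nb^k\alpha\rangle|\le1$. Take $\x=(X,Y)$ with $Y=nb^k$ and $|Y\alpha-X|=\delta/n$. Choose $j$ with
\[q_j\le n\sqrt{b^k/\delta}<(A+1)q_j .\]
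Then $j$ is large, and $\y=M_j^{-1}\x$ satisfies $\eta M_j(\y)=Y\equiv0\pmod{b^k}$ and
\[\|\y\|\le q_j\delta/n+Y/q_j\le(A+2)\sqrt{\delta b^k}.\]
By \eqref{short}, $\delta\ge c/(4(A+2)^2)$. This bound does not depend on $k$.
\end{proof}

\section{Corners, Tiles and Walls}\label{sec:walls}

The following notation is fixed:
\[\omega=e^{2\pi i/3},\quad\zeta=e^{\pi i/6},\quad u=2+\sqrt3,\quad K=\Q(\sqrt3),\]
\[h(t)=t^4+t^2+1,\qquad f_\pm(t)=t^2\mp\sqrt3\,t+1 .\]
Then $f_+f_-=t^4-t^2+1$ and $h(t^2)=h(t)f_+(t)f_-(t)$. The set of roots of $h$ is $\Sigma=\{\omega,\ob,-\omega,-\ob\}$. Functions on $\Sigma$ are listed in this order.

\subsection{Corners}

For $s\in\PP^1(\C)$ let $\varpi$ be the local parameter $t-s$, or $1/t$ if $s=\infty$. A \textbf{coordinate} at $s$ is a M\"obius function $w$ of a fixed variable $z$, with coefficients in $\C((\varpi))$. It is \textbf{rational} if the coefficients lie in $\C(t)$. A \textbf{vertex} $[w]$ is a coordinate taken up to composition with $\PGL_2(\C[[\varpi]])$.

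The vertices at $s$ form a tree \cite[Chapter II]{Serre}. The neighbours of $[w]$ are $[(w-Z)/\varpi]$ for $Z\in\C$, and $[\varpi w]$. They are said to lie in \textbf{direction} $Z$ and direction $\infty$ respectively, with respect to $w$.

\begin{definition}\label{corner}
A \textbf{corner} consists of a vertex at each $s\in\PP^1(\C)$, equal to $[z]$ for all but finitely many $s$, and a marked neighbour of the vertex at each $s\in\Sigma$. Corners, and families of corners, are \textbf{isomorphic} if they differ by a substitution for $z$ from $\PGL_2(\C(t))$.

A rational coordinate $w$ is \textbf{normal of degree} $d\ge0$ for a corner if the vertex is $[w]$ at every $s\in\C$ and is $[w/t^d]$ at $\infty$. The directions $(F_1,F_2,F_3,F_4)$ of the marked neighbours are then the \textbf{flags} of $w$.
\end{definition}

Two normal coordinates of a corner differ by a matrix in $\GL_2(\C[t])$. Comparing degrees of its entries shows that $d$ is unique. It also shows that $w$ is unique up to $\PGL_2(\C)$ if $d=0$, and up to $w\mapsto cw+P(t)$ with $c\in\C^\times$ and $\deg P\le d$ if $d>0$. For $d=0$, the cross-ratio
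\begin{equation}\label{nu}
\nu=N/D,\qquad N=(F_1-F_3)(F_2-F_4),\quad D=(F_1-F_4)(F_2-F_3)
\end{equation}
is therefore an invariant of the corner.

\begin{definition}\label{types}
A corner has one of the following \textbf{types} if it has a normal coordinate with the degree and flags shown.
\[\begin{array}{c|cccccc}
\text{type}&O&C&S_1&S_2&H_1&H_0\\\hline
d&1&0&0&0&0&2\\
\text{flags}&s^2\ \text{or}\ s^{-1}&(2,1,0,\infty)&(0,\infty,0,\infty)&(0,\infty,\infty,0)&(0,0,\infty,\infty)&(0,0,0,0)
\end{array}\]
Here $s^2$ and $s^{-1}$ are functions on $\Sigma$. Type $S$ means $S_1$ or $S_2$, and type $H$ means $H_0$ or $H_1$. Corners of these four types are \textbf{split}.
\end{definition}

A corner of degree $0$ has type $C$ exactly when $\nu=2$. The functions $1,s,s^2,s^{-1}$ are a basis of $\C^\Sigma$. So a corner of type $O$ has only one normal coordinate with the flags shown. This is its \textbf{canonical coordinate}.

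\subsection{Tiles and Doubling}

\begin{definition}\label{tile}
A \textbf{tile} is a family of four corners that agree away from $0$ and $\infty$, obtained by choosing an end of a fixed edge at $0$ and an end of a fixed edge at $\infty$. It is \textbf{good} if two opposite corners have type $O$, and the other two have type $C$, $S$ or $H$ but are not both of type $H$.
\end{definition}

Choose $f\in\{f_+,f_-\}$. The \textbf{double} of a corner is defined in three steps.
\begin{enumerate}
\item Substitute $t^2$ for $t$, so that a vertex $[w(t)]$ at $s^2$ gives the vertex $[w(t^2)]$ at $s$. There are now marks at the eight roots of $h(t^2)$.
\item At the two roots of $f$, replace the vertex by its marked neighbour.
\item Erase the marks at the four roots of $f_+f_-$. Those on $\Sigma$ remain.
\end{enumerate}
An edge at $0$ or $\infty$ becomes a path of length two, starting in the same direction. A tile therefore doubles to a $2\times2$ block of tiles. Doubling respects isomorphism.

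\subsection{The Wall of an Infinite Product}\label{sec:wall}

Let $\eps=(\eps_k)_{k\ge0}$ be a sequence of signs, and put
\[\Pi_\eps(t)=\prod_{k\ge0}f_{\eps_k}(t^{2^k})^{-1}.\]
This is a unit of $\Z[\sqrt3][[t]]$, and is holomorphic without zeros on $|t|<1$. The four \textbf{ends} are
\[x^+=t^2\Pi_\eps(1/t),\qquad x^-=-u\,x^+,\qquad y^+=-\Pi_\eps(t),\qquad y^-=-u\,y^+.\]
Let $\sigma$ be the conjugation of $K$, acting on coefficients. The identity $f_+f_-=h(t^2)/h(t)$ makes $\Pi_\eps\Pi_\eps^\sigma$ telescope. Hence
\begin{equation}\label{norm}
x\,x^\sigma=h(t)\qquad\text{for each of the four ends }x .
\end{equation}
Define coordinates at $\infty$ and at $0$ by
\[E_n^\infty=t^n\,\frac{z-x^+}{z-x^-},\qquad E_m^0=t^{-m}\,\frac{z-y^+}{z-y^-}.\]

\begin{definition}\label{wall}
The \textbf{wall} $\W_\eps$ is the family of corners indexed by $(m,n)\in\Z^2$ with vertex $[E_m^0]$ at $0$, vertex $[E_n^\infty]$ at $\infty$, vertex $[z]$ elsewhere, and marked neighbour $[z/(t-s)]$ at each $s\in\Sigma$. Its tiles correspond to the unit squares of $\Z^2$.
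\end{definition}

Let $\eps'$ be $\eps$ with its first term removed. Then $\Pi_\eps(t)=\Pi_{\eps'}(t^2)/f_{\eps_0}(t)$, and the four ends obey the same relation. It follows that
\begin{equation}\label{selfsim}
\text{the double of }\W_{\eps'}\text{ by }f_{\eps_0},\text{ written in the variable }z/f_{\eps_0},\text{ is }\W_\eps .
\end{equation}
The corner $(m,n)$ goes to the corner $(2m,2n)$.

\begin{remark}
For $m,n\ge0$, a normal coordinate at $(m,n)$ is a basis of rational approximations to $y^+$ at $0$ and $x^+$ at $\infty$. This quadrant is thus a two-point Pad\'e table. Its determinants belong to the number wall of the doubly infinite coefficient sequence of $x^+-y^+$. No determinant will need to be computed.
\end{remark}

\section{Lemmata on the Tiles and Coordinates of a Wall}\label{sec:lemmata}

The three statements below are proved in Section \ref{sec:comb}.

\begin{lemma}[Doubling Lemma]\label{doubling}
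There are finitely many good tiles up to isomorphism, and the double of a good tile consists of good tiles. Every tile of $\W_\eps$ is good, and the corner $(m,n)$ has type $O$ when $m+n$ is odd.
\end{lemma}

For $a=(m,n)$ with $m+n$ odd, let $g_a$ be the canonical coordinate of this corner. By uniqueness, $g_a$ is fixed by all automorphisms of $\C$ over $K$, so it is defined over $K$. It represents $[z]$ at every $s\in\C^\times$. It is therefore given by a matrix over $K[t,t^{-1}]$ whose determinant is a monomial.

For an invertible $2\times2$ matrix $M$ and a place $v$, put
\[\Delta_v(M)=\|M\|_v^2/|\det M|_v .\]
This does not change when $M$ is scaled. If $v$ is finite and $M$ has entries in $K(t)$, the Gauss norm is meant. On polynomials, this is the largest absolute value of a coefficient.

\begin{lemma}[Bounded denominators]\label{denom}
For each finite place $v$ of $K$, $\Delta_v(g_a)$ is bounded independently of $a$ and $\eps$. It equals $1$ if $v\nmid6$.
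\end{lemma}

Since $g_a$ is normal of degree $1$,
\[P_a^\infty=(g_a/t)\circ(E_n^\infty)^{-1}\in\PGL_2(K[[1/t]]),\qquad P_a^0=g_a\circ(E_m^0)^{-1}\in\PGL_2(K[[t]]).\]

\begin{lemma}[Bounded values]\label{values}
There are $\rho>1$ and constants $C_v$, indexed by the places of $K$ and almost all equal to $1$, with the following property. For all $a$, all $\eps$ and all nonzero $T$ algebraic over $K_v$,
\[\Delta_v\bigl(P_a^\infty(T)\bigr)\le C_v\ \text{ if }|T|_v>\rho_v,\qquad\Delta_v\bigl(P_a^0(T)\bigr)\le C_v\ \text{ if }|T|_v<1/\rho_v .\]
Here $\rho_v=\rho$ if $v$ is archimedean, and $\rho_v=1$ otherwise.
\end{lemma}

\section{Specialising a Wall to a Number Field}\label{sec:spec}

\begin{proof}[Proof of Theorem \ref{main}]
Since $h(T^2)=h(T)\bigl((T^2-1)^2+T^2\bigr)$, the hypothesis passes from $T$ to $T^2$. The conclusion passes back, with a different $c$. It may therefore be assumed that $|\log|T|_v|$ is as large as required at every archimedean place.

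The identity $h(T)=(T^2-1)^2+3T^2$ shows that the quaternion algebra $(-3,h(T))$ splits over $F$. By hypothesis, so does $(-1,h(T))$. Hence $(3,h(T))$ splits. Let $L=F(\sqrt3)$. If $L\ne F$, there is $\theta\in L$ with $\theta\theta^\sigma=h(T)$.

\subsubsection*{The Product Formula}

Fix $\eps$ and $a=(m,n)$ with $m+n$ odd. For a place $w$ of $L$, let $M_w$ be $E_n^\infty(T)$ if $|T|_w>1$, be $E_m^0(T)$ if $|T|_w<1$, and be the identity otherwise. The series are evaluated in $L_w$. In these three cases, $g_a(T)M_w^{-1}$ equals $\diag(T,1)P_a^\infty(T)$, $P_a^0(T)$ and $g_a(T)$ respectively.

In the last case $w$ is finite and $\Delta_w(g_a(T))\le\Delta_w(g_a)$, because $\det g_a$ is a monomial. By Lemmata \ref{denom} and \ref{values}, $\Delta_w(g_a(T)M_w^{-1})$ is bounded independently of $a$, by $1$ for almost all $w$.

Let $\z\in L^2$ be nonzero. The product formula gives
\[\prod_w\bigl(\|g_a(T)\z\|_w^2/|\det g_a(T)|_w\bigr)^{d_w}\ge1 .\]
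Consequently
\begin{equation}\label{overL}
\prod_w\left(\frac{\|M_w\z\|_w^2}{|\det M_w|_w}\right)^{d_w}\gg1,
\end{equation}
uniformly in $\z$, $m$ and $n$. Changing $n$ by $1$ affects only the constant, so the parity condition can be dropped. If $|T|_w>1$, the quotient in \eqref{overL} is comparable to
\[|T|_w^n\,|z_1-x^+(T)z_2|_w^2+|T|_w^{-n}\,|z_1-x^-(T)z_2|_w^2 .\]
If $|T|_w<1$, the same holds with $y^\pm$ and $-m$ in place of $x^\pm$ and $n$. When $L=F$, this is \eqref{mainineq}.

\subsubsection*{Descent to $F$}

Suppose that $L\ne F$. For $S$-integral $\x=(X,Y)$, put $\xi=X+Y\sqrt3$ and apply \eqref{overL} to $\z=(\theta\xi,\xi^\sigma)$. The product over the places not above $S$ is bounded above.

Let $v\in S$, and let $x$ be one of the two ends used at $v$, evaluated at $T$ in $F_v\otimes_\Q K$. By \eqref{norm}, $x/\theta$ has norm $1$. Hilbert's Theorem 90 gives an invertible $\kappa\in F_v\otimes_\Q K$ with $x/\theta=\kappa/\kappa^\sigma$. Then
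\[\theta\xi-x\xi^\sigma=\frac{\theta\sqrt3}{\kappa^\sigma}\cdot\lambda(\x),\qquad\lambda(\x)=\frac{\kappa^\sigma\xi-\kappa\xi^\sigma}{\sqrt3},\]
and $\lambda$ has coefficients in $F_v$. The two ends give independent forms $\lambda_v^\pm$. All places above $v$ involve these same two forms, so \eqref{overL} becomes \eqref{mainineq}.

\subsubsection*{Transcendence}

Let $\tau\in\C^\times$ be small. If $\eps$ and $\tilde\eps$ first differ at index $k$, then
\[\Pi_\eps(\tau)/\Pi_{\tilde\eps}(\tau)=1\pm2\sqrt3\,\tau^{2^k}+O\bigl(|\tau|^{2^{k+1}}\bigr)\ne1 .\]
So $\Pi_\eps(\tau)$ is algebraic for only countably many $\eps$. At an archimedean place, the slope of $\lambda_v^+$ is a M\"obius function of $\Pi_\eps(T^{\pm1})$ with algebraic coefficients. Any $\eps$ outside a countable set completes the proof.
\end{proof}

\section{Integer Bases and Real Quadratic Fields}\label{sec:apps}

\begin{proof}[Proof of Theorem \ref{bases}]
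Apply Theorem \ref{main} with $F=\Q$ and $T=b$. Scale the forms $\lambda_p^\pm$, for $p\mid b$, to be primitive over $\Z_p$. Scale $\lambda_\infty^+$ to be $X-\beta Y$, where $\beta$ is transcendental. Let $\lambda=(\lambda_p^+)_{p\mid b}$.

Suppose that $\x\in\Z^2$ is nonzero and $\lambda(\x)\equiv0\pmod{b^k}$. Take $m=k$. The factor at $p$ in \eqref{mainineq} is then at most twice the $p$-adic absolute value of $b^k$. Hence
\[b^n|X-\beta Y|^2+b^{-n}\|\x\|^2\gg b^k\qquad\text{for all }n\in\Z .\]
Choosing $n$ to balance the two terms gives \eqref{hyp}, and Theorem \ref{transfer} applies.

It remains to supply the bases. First, $h(48)=(48^2+7^2)(36^2+31^2)$. More generally, let $x^2-65y^2=1$ and $b=3y$. Then
\[h(b)=(1+14b^2)^2-3b^2(9+65b^2)=(1+14b^2)^2-3(3bx)^2 .\]
So $(3,h(b))$ splits, and hence so does $(-1,h(b))$. That is, $h(b)$ is a sum of two squares. The powers of $129+16\sqrt{65}$ are purely periodic modulo any positive integer, so that integer divides some $y>0$.
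\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Here $S$ consists of the two real places, with $|T|>1$ at one and $|T|<1$ at the other. So $m$ and $n$ act on different factors of \eqref{mainineq}. Minimising over each gives the stated infimum.

By Mahler's criterion, the diagonal orbit defined by the four forms is bounded. If it were compact, $\lambda_1^+$ would be an eigenvector of a non-scalar matrix in $\SL_2(\OO_F)$, and its slope would be algebraic.

For $\Q(\sqrt3)$, take $T=u$. Then $h(T)=15T^2=(2\sqrt3\,T)^2+(\sqrt3\,T)^2$. For $k\ge1$, let $T+T^{-1}=2k^2+1$. Then
\[h(T)=(2k^2T)^2+(2kT)^2,\qquad F=\Q\Bigl(\sqrt{(2k^2-1)(2k^2+3)}\Bigr).\]
The case $k=1$ is $\Q(\sqrt5)$. Any prime congruent to $1$ modulo $8$ divides $2k^2-1$ exactly once for a suitable $k$, and then ramifies in $F$. So infinitely many fields occur.
\end{proof}

\section{Combinatorics on Tiles}\label{sec:comb}

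Given a tile and a corner of type $C$, $S$ or $H$, let $w$ be a normal coordinate as in Definition \ref{types}. The tile is determined by two directions: $Z_0$ at $0$, with respect to $w$, and $Z_\infty$ at $\infty$, with respect to $w/t^d$. At a split corner $w$ is unique up to scaling, and $r=Z_0/Z_\infty$ is called the \textbf{ratio}.

\subsection{Tiles with a Split Corner}

\begin{lemma}\label{split}
Suppose a tile has a split corner. The two adjacent corners have type $O$ if and only if $Z_0,Z_\infty\in\C^\times$. In that case, the opposite corner has type $C$, $S$ or $H$ for exactly the following ratios.
\[\begin{array}{c|ccc}
\text{corner}&\text{opposite }C&\text{opposite }S&\text{opposite }H\\\hline
S_1&\pm i\ob&-\ob&\ob\\
S_2&\pm i&-1&1\\
H_0,\ H_1&2\pm\sqrt3&-1&1
\end{array}\]
\end{lemma}

\begin{proof}
The neighbour in direction $0$ or $\infty$ has degree $3$, or has degree $1$ with two infinite flags or four equal flags. None of these has type $O$. Otherwise, scale $w$ so that $Z_\infty=1$ and $Z_0=r$.

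For $H_0$, the adjacent corners have normal coordinates $t^2-w$ and $(r-w)/(rt)$ of degree $1$, with flags $s^2$ and $s^{-1}$. The opposite corner has the normal coordinate $(t^2+r-w)/t$ of degree $0$.

For the other three types, the adjacent corners have normal coordinates $(1+w)/(1-w)$ and $t(r+w)/(r-w)$ of degree $1$. Their flags are $\chi$ and $s\chi$, where
\[\chi=\frac{2s^2+1}{\ob-\omega}\ \text{ for }S_1,\qquad\chi=\frac{s-s^{-1}}{\omega-\ob}\ \text{ for }S_2,\qquad\chi=s^3\ \text{ for }H_1 .\]
On $\Sigma$ one has $s^3=-s-s^{-1}$. So, modulo $1$ and $s$, each of $\chi$ and $s\chi$ is a nonzero multiple of $s^2$ or of $s^{-1}$. Both corners have type $O$.

If $r=1$ for these three types, the opposite corner has the normal coordinate $t(1+w)/(1-w)$ of degree $2$, with flags $s\chi$. These agree with a quadratic polynomial for $S_2$ and $H_1$, which gives type $H_0$. For $S_1$ they do not. If $r\ne1$, the opposite corner has the normal coordinate $(w-r)/(t(w-1))$ of degree $0$.

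The opposite corners of degree $0$ are therefore as follows.
\[\begin{array}{c|c|c}
\text{corner}&\text{flags of the opposite corner}&\nu\\\hline
S_1&(r\ob,\ \omega,\ -r\ob,\ -\omega)&4\omega r/(1+\omega r)^2\\
S_2&(r\ob,\ \omega,\ -\ob,\ -r\omega)&(1+r)^2/r\\
H_1&(r\ob,\ r\omega,\ -\ob,\ -\omega)&(1+r)^2/(1-r+r^2)\\
H_0&(\omega+r\ob,\ \ob+r\omega,\ -\omega-r\ob,\ -\ob-r\omega)&4(1-r+r^2)/(1+r)^2
\end{array}\]
Such a corner has type $C$ when $\nu=2$, and is split when its flags coincide in two pairs. Solving these conditions gives the table.
\end{proof}

\subsection{Tiles with a Corner of Type $C$}

\begin{lemma}\label{typeC}
Let $q(Z)=Z^2-2Z+2$. Suppose a tile has a corner of type $C$ whose adjacent corners have type $O$. Then
\[q(Z_\infty)\,q(\zeta^{-2}Z_\infty)=0,\qquad q(Z_0)\,q(\zeta^2Z_0)=0 .\]
\end{lemma}

\begin{proof}
Neither direction is a flag, since a corner of type $O$ has finite flags. The adjacent corners have normal coordinates $1/(w-Z_\infty)$ and $t/(w-Z_0)$. Their flags are $G(Z_\infty)$ and $s\,G(Z_0)$, where
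\[G(Z)=\Bigl(\frac1{2-Z},\ \frac1{1-Z},\ -\frac1Z,\ 0\Bigr).\]
If $G$ lies in the span of $1,s,s^{-1}$, or $sG$ in that of $1,s,s^2$, then $G_1+G_3=G_2+G_4$. This says $q(Z)=0$.

If $G$ lies in the span of $1,s,s^2$, then $\ob(G_1-G_3)=\omega(G_2-G_4)$. This says
\begin{equation}\label{q2}
Z^2-2(1+\omega)Z+2\omega=0,
\end{equation}
and the left side is $\zeta^4q(\zeta^{-2}Z)$. If $sG$ lies in the span of $1,s,s^{-1}$, the same holds with $\omega,\zeta$ replaced by their complex conjugates.
\end{proof}

\subsection{Proof of the Doubling Lemma}

Finiteness follows from Lemmata \ref{split} and \ref{typeC}. An automorphism of $\C$ fixing $\omega$ and negating $\sqrt3$ preserves all types, so it is enough to double by $f=f_+=(t-\zeta)(t-\bar\zeta)$. Note that $\zeta^2=-\ob$ and $\bar\zeta^2=-\omega$. Put $\mu=(t-\zeta)/(t-\bar\zeta)$, so that $\mu(0)=\zeta^2$ and $\mu(\infty)=1$.

\subsubsection*{Type $O$ Doubles to Type $C$}

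Let $w$ be the canonical coordinate. At the roots of $f$ one has $t^4=t^2-1$ and $t^{-2}=1-t^2$. So the double has the normal coordinate $(w-t^2+1)/f$ or $(w+t^2-1)/f$, of degree $0$, according as the flags of $w$ are $s^2$ or $s^{-1}$. Its flags are $f_-(s)$ or $f_-(1/s)$.

Put $\gamma=\sqrt3-1$ and $\delta=\sqrt3+1$. The first list of flags is $(\omega\gamma,\ob\gamma,-\omega\delta,-\ob\delta)$, and the second is its complex conjugate. In both cases
\[\nu=\frac{(\gamma+\delta)^2}{\gamma^2-\gamma\delta+\delta^2}=\frac{12}6=2 .\]

\subsubsection*{Split Corners Remain Split}

The definition of doubling gives the following table.
\[\begin{array}{c|cccc}
\text{corner}&S_1&S_2&H_1&H_0\\\hline
\text{normal coordinate of the double}&1/(\mu w)&\mu/w&fw&w/f\\
\text{type of the double}&S_1&S_1&H_0&H_0\\
\text{new ratio}&-\omega/r&-\ob/r&r&r
\end{array}\]
The ratios listed in Lemma \ref{split} are $\ob i^k$ for $S_1$ and $i^k$ for $S_2$. So in each case a listed ratio becomes a listed ratio.

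\subsubsection*{Type $C$ Doubles to Type $S_2$}

The values of $\mu$ on $\Sigma$ are $\zeta\cdot(\gamma,\delta/2,\delta,\gamma/2)$. The pulled-back flags of $w$ there are $(1,2,1,2)$. So $V=\mu w/\zeta$ is normal of degree $0$ for the double, with flags $(\gamma,\delta,\delta,\gamma)$. The double has type $S_2$, with the coordinate $(V-\gamma)/(V-\delta)$.

With respect to $V$, the two directions are $Z_\infty/\zeta$ and $\zeta Z_0$. For a good tile, Lemma \ref{typeC} shows that both are roots of
\[q(\zeta V)\,q(\bar\zeta V)=V^4-2\sqrt3V^3+6V^2-4\sqrt3V+4=\tfrac18\bigl(\delta^2(V-\gamma)^4+\gamma^2(V-\delta)^4\bigr).\]
Hence $(V-\gamma)/(V-\delta)$ has fourth power $-\gamma^2/\delta^2$ in both directions. The directions lie in $\C^\times$ and the new ratio satisfies $r^4=1$, so it is listed.

\subsubsection*{Assembling the Block}

Take a good tile. By the above, its two corners not of type $O$ double to split corners, with directions in $\C^\times$ and listed ratios. The midpoint of each side of the block is adjacent to one of these two corners, so it has type $O$ by Lemma \ref{split}. The centre is opposite to both, so it has type $C$, $S$ or $H$. The other two corners of the block have type $C$.

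It remains to exclude two opposite corners of type $H$. A doubled corner has type $H$ only if the original did, and then the ratio is unchanged. That ratio is not $1$, because the original tile is good. So the centre does not have type $H$ in this case. All four tiles are good.

\subsubsection*{The Wall}

The corner $(0,0)$ of $\W_\eps$ has type $H_0$, with $w=z$. Its directions are $Z_0\in\{-1,u\}$ and $Z_\infty\in\{1,-u\}$. The four tiles around it have ratios $-1,u,u^{-1},-1$, so they are good. By \eqref{selfsim} and induction on $j$, all tiles in $[-2^j,2^j]^2$ are good, for every $\eps$. The corners with $m+n$ odd are the midpoints of sides of blocks, so they have type $O$. This proves Lemma \ref{doubling}.\qed

\subsection{Proof of Lemma \ref{denom}}

\subsubsection*{Odd Places}

Let $R=\Z[1/2,\zeta]$, and define functions on $\Sigma$ by
\[\psi_1=(s^2-1)/\sqrt3,\qquad\psi_2=(s^{-1}-s)/\sqrt3 .\]
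Their values are twelfth roots of unity. The even pair $1,\psi_1$ and the odd pair $s,\psi_2$ each have determinant $-i$ on the points $\omega,\ob$. So $1,s,\psi_1,\psi_2$ is a basis of $R^\Sigma$.

For a canonical coordinate $g$, put $\tilde g=(g-1)/\sqrt3$ or $\tilde g=(g-t)/\sqrt3$, so that the flags of $\tilde g$ are $\psi\in\{\psi_1,\psi_2\}$. The claim is that \emph{the two coordinates $\tilde g$ of a good tile differ by an element of $\GL_2(R[t,t^{-1}])$.}

A good tile has a corner of type $C$ or $S$. Let $w$ be its normal coordinate and let $Z$ be either direction. The flags $G$ of $1/(w-Z)$ lie in $R$, and the quantity $N-4D$ formed from them as in \eqref{nu} is a unit of $R$. This is checked in two cases.
\begin{itemize}
\item For type $S$, scale $w$ so that both directions are twelfth roots of unity. The flags are $0$ and $-1/Z$, twice each. One of $N,D$ is zero and the other is a unit.
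\item For type $C$, the values at $0,1,2$ of $q$ are $2,1,2$, and those of the quadratic \eqref{q2} are $2\omega,-1,-2\omega$. Their roots lie in $R$. So $Z$, $1-Z$ and $2-Z$ are units. Hence $D=1/(Z(1-Z)(2-Z))$ is a unit, and $N=2D$.
\end{itemize}
On the other hand, $N=4D$ for every affine function of $s$ or of $s^{-1}$. Thus neither $G$ nor $sG$ is congruent to an affine function of $s$ modulo any maximal ideal of $R$.

The two corners of type $O$ have normal coordinates $1/(w-Z_\infty)$ and $t/(w-Z_0)$, with flags $G(Z_\infty)$ and $sG(Z_0)$. Each coordinate equals $c\tilde g+c_0+c_1t$ for some constants, and so has flags $c\psi+c_0+c_1s$. The basis above shows that $c,c_0,c_1\in R$. The previous paragraph shows that $c$ is a unit. Both coordinates $\tilde g$ therefore differ from $w$ by elements of $\GL_2(R[t,t^{-1}])$, which proves the claim.

The corners of type $O$ in the wall are connected through diagonals of tiles, and $g_{(0,1)}=t^2-z$. Hence $\Delta_v(g_a)=1$ for $v\nmid6$, and $\Delta_v(g_a)\le|3|_v^{-1}$ for $v\mid3$.

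\subsubsection*{A Galois Symmetry}

Let $J(z)=h(t)/z$. By \eqref{norm}, $J$ takes each end to its conjugate. More precisely,
\begin{equation}\label{EJ}
E^\sigma\circ J=-u\,E\qquad\text{for }E=E_n^\infty\text{ and }E=E_m^0 .
\end{equation}
At $s\in\Sigma$, the map $J$ exchanges $[z]$ and $[z/(t-s)]$. At other points of $\C^\times$ it fixes $[z]$.

Consider the corner obtained from the corner $a$ by exchanging vertex and marked neighbour at all four points of $\Sigma$. By the above, it has type $O$ and canonical coordinate $g_a^\sigma\circ J$. This exchange respects isomorphism, and there are only two corners of type $O$ up to isomorphism. Therefore
\begin{equation}\label{galois}
g_a^\sigma\circ J=A\circ g_a,
\end{equation}
where $A$ is one of two fixed elements of $\PGL_2(K(t))$.

\subsubsection*{The Place Above $2$}

In this part $|\cdot|$ is the $2$-adic Gauss norm on $K(t)$, which is $\sigma$-invariant. The first step is to show that
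\begin{equation}\label{aniso}
|c_1c_1^\sigma-h\,c_2c_2^\sigma|\ge|2|\qquad\text{whenever }\max(|c_1|,|c_2|)=1 .
\end{equation}
This is clear if $|c_1|\ne|c_2|$. Otherwise write $c_1/c_2=x+y\sqrt3$ with $x,y\in\Q(t)$ of norm at most $1$. Put $\Phi=t^2+t+1$, so that $h=\Phi^2-2t\Phi$. If \eqref{aniso} fails, then
\[(x+y)^2-2xy\equiv\Phi^2-2t\Phi\pmod4 .\]
Hence $x+y\equiv\Phi$ and then $xy\equiv t\Phi$ modulo $2$. The reduction $\bar x$ of $x/\Phi$ satisfies $\bar x^2+\bar x=t/\Phi$ in $\mathbb F_2(t)$. This is impossible, since the poles of the left side have even order.

Represent $g_a^{-1}$ by a matrix $M$ with $\|M\|=1$, and $J$ by $\left(\begin{smallmatrix}0&h\\1&0\end{smallmatrix}\right)$. By \eqref{galois}, $JM=\kappa M^\sigma A$ for a scalar $\kappa$, and $|\kappa|\le\|A^{-1}\|$. Multiplying by the adjugate of $M^\sigma$ gives
\[\operatorname{adj}(M^\sigma)JM=\kappa\det(M^\sigma)A .\]
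For each column $(c_1,c_2)$ of $M$, the left side has an entry $\pm(c_1c_1^\sigma-hc_2c_2^\sigma)$. By \eqref{aniso}, $|\det M|\gg1$. This proves Lemma \ref{denom}.\qed

\subsection{Proof of Lemma \ref{values}}

The argument is given for $P_a=P_a^\infty$. The one for $P_a^0$ is the same, with $t$ as local parameter in place of $1/t$. All finite sets and implied constants below are independent of $a$ and $\eps$.

\subsubsection*{Finite Places}

The matrix of $E_n^\infty$ has coefficients in $\Z[\sqrt3]$. Its determinant is $(1+u)\Pi_\eps(1/t)$ times a power of $t$. Multiplying $\diag(1,t)\,g_a\operatorname{adj}(E_n^\infty)$ by a suitable power of $t$ gives a representative of $P_a$ in $\GL_2(K[[1/t]])$. Its coefficients are bounded by $\|g_a\|_v$. Its determinant is $(1+u)\Pi_\eps(1/t)$ times the coefficient of the monomial $\det g_a$. Hence
\begin{equation}\label{finite}
\Delta_v(P_a(T))\le\Delta_v(g_a)/|1+u|_v\qquad\text{for }|T|_v>1\text{ and for }T=\infty .
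\end{equation}
Since $1+u$ has norm $6$, Lemma \ref{denom} gives the required bound.

\subsubsection*{The Constant Terms Form a Finite Set}

The map $P_a(\infty)$ sends $0$ and $\infty$ to the directions, with respect to $g_a/t$, of the two edges at $\infty$ that leave the corner $a$. Each direction is determined by the isomorphism class of a good tile. Therefore
\[P_a(t)=Q_a\,U_a(t)\,\diag(c_a,1),\qquad U_a(\infty)=1,\]
where $Q_a$ lies in a finite subset of $\PGL_2(K)$ and $c_a\in K^\times$.

By \eqref{finite}, the fractional ideal $(c_a)$ lies in a finite set. By \eqref{EJ} and \eqref{galois},
\[P_a^\sigma=A'P_a\diag(-1/u,1),\qquad A'=\diag(1,t)\,A\,\diag(t,1).\]
In particular $A'\in\PGL_2(K[[1/t]])$. Evaluating at $\infty$ shows that $c_a^\sigma/c_a$ lies in a finite set. So does the norm $c_ac_a^\sigma$, and hence so does $c_a$.

\subsubsection*{Archimedean Places}

Fix an embedding of $K$ in $\C$. It now suffices to find $C$ and $\rho$ such that every $U_a$ has a representative with
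\begin{equation}\label{arch}
\|U_a(t)-1\|_{\mathrm{op}}\le C/|t|\qquad\text{for }|t|\ge\rho .
\end{equation}
Indeed, one can then enlarge $\rho$ until $C/\rho\le1/2$. The proof of \eqref{arch} is by induction on $\|a\|$, for all $\eps$ at once.

If $\|a\|=1$, then $g_a$ does not depend on $\eps$. So $U_a$ is holomorphic and uniformly bounded on $2\le|t|\le\infty$, and \eqref{arch} follows from the Schwarz lemma.

Let $a=(m,n)$ with $\|a\|\ge2$. Let $\eps''$ be $\eps$ with its first two terms removed, and mark the objects attached to $\W_{\eps''}$ with two primes. A tile of $\W_{\eps''}$ containing the point $a/4$ has a corner $a'=(m',n')$ of type $O$ with $|n-4n'|\le2$. Moreover $\|a'\|<\|a\|$.

By \eqref{selfsim}, the corner $a$ lies in the block obtained by doubling this tile twice. Under that identification, $E_n^\infty=t^{n-4n'}(E_{n'}^{\infty})''(t^4)$. The change of coordinates from $g_{a'}''(t^4)$ to $g_a$ depends only on the isomorphism class of the tile, on $\eps_0$ and $\eps_1$, and on the positions of the two corners. It therefore lies in a finite set. It follows that
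\[U_a(t)=B(t)\cdot\Lambda\,U_{a'}''(t^4)\,\Lambda^{-1},\qquad\Lambda=\diag\bigl(t^{n-4n'}c_a/c_{a'}'',\,1\bigr),\]
where $B$ lies in a finite subset of $\PGL_2(K(t))$.

As a formal series, the second factor is $1+O(t^{-2})$. So $B(\infty)=1$, and there is $C_0$ with $\|B(t)-1\|_{\mathrm{op}}\le C_0/|t|$ for $|t|\ge C_0$. By induction, for $|t|\ge\rho$ the second factor is within $C_1C/|t|^2$ of the identity, where $C_1$ bounds all ratios of the numbers $c_a$. Choose $C\ge2C_0$ large enough for the base case, and $\rho\ge\max(2,C_0,4C_1)$. Then
\[\|U_a(t)-1\|_{\mathrm{op}}\le\frac{C_0}{|t|}+\frac{2C_1C}{|t|^2}\le\frac C{|t|}.\]
This proves \eqref{arch}, and with it Lemma \ref{values}.\qed

\section*{Glossary}
\addcontentsline{toc}{section}{Glossary}

\begin{itemize}
\item $c(\alpha)$: the Lagrange constant, Section 1.
\item $\omega$, $\zeta$, $u$, $K$, $h$, $f_\pm$, $\Sigma$: beginning of Section \ref{sec:walls}.
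\item \textbf{Corner}, \textbf{normal coordinate}, \textbf{flags}: Definition \ref{corner}.
\item \textbf{Types} $O$, $C$, $S$, $H$, and \textbf{canonical coordinate}: Definition \ref{types} and below.
\item \textbf{Tile}, \textbf{good tile}, \textbf{double}: Definition \ref{tile} and below.
\item $\Pi_\eps$, the \textbf{ends} $x^\pm,y^\pm$, and the \textbf{wall} $\W_\eps$: Section \ref{sec:wall}.
\item $g_a$, $\Delta_v$, $P_a^\infty$, $P_a^0$: Section \ref{sec:lemmata}.
\item $Z_0$, $Z_\infty$ and the \textbf{ratio} $r$: beginning of Section \ref{sec:comb}.
\end{itemize}

\end{document}
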